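\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\adj}{adj}
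\DeclareMathOperator{\area}{Area}

\title{Counting exact polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the exact polynomials in two variables with a given Newton polygon and given boundary coefficients. For generic boundary coefficients they are enumerated, with multiplicities read off from their singularities, by the Gopakumar--Vafa numbers of the corresponding linear system. For arbitrary boundary coefficients these numbers are upper bounds. This proves in every genus the finiteness expected by Guilloux and March\'e. It also shows that an exact polynomial of maximal genus is determined by its boundary, and it bounds the fields of definition of the factors of $A$-polynomials.
\end{abstract}

\maketitle

\section*{Introduction}

The $1$-form
\[\eta=\log|y|\,d\arg x-\log|x|\,d\arg y\]
on the torus $T=(\C^*)^2$ is closed on every complex curve. An irreducible Laurent polynomial $P$ is \emph{exact} when $\eta$ has a primitive $V$, the \emph{volume function}, on the normalization of the curve $P=0$. The factors of $A$-polynomials of $3$-manifolds are exact \cite{CCGLS}, and the Mahler measure of an exact polynomial is a finite combination of values of $V$ \cite{BRV,GM}. In this article we determine how many exact polynomials there are.

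Fix a Newton polygon $\Delta$ with $g$ interior lattice points, and fix the coefficients $\partial$ on its boundary. The polynomials with this boundary form an affine space $B$ of dimension $g$. None of them is exact unless $\partial$ is \emph{tempered}, meaning that the side polynomials have all their roots on the unit circle. Guilloux and March\'e \cite[Section 4]{GM} asked which members of $B$ are exact. They obtained a finiteness theorem in genus at most one and expected finiteness in general. The question goes back to a remark of Boyd and Rodriguez-Villegas on continuous families \cite[Section 8]{BRV}. Exactness is a system of transcendental equations, and we know of no general result on its solutions in higher genus.

The number of solutions turns out to be an algebraic invariant. For an integral projective curve $C$ with planar singularities, let $C^{[n]}$ be the Hilbert scheme of $n$ points. Following Pandharipande and Thomas \cite{PT}, define integers $n_h(C)$ by
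\[\sum_{n\ge0}\chi(C^{[n]})\,q^{\,n+1-p_a(C)}=\sum_h n_h(C)\Big(\frac{q}{(1-q)^2}\Big)^{1-h}.\]
They are non-negative. If $C$ is smooth, $n_h(C)$ is $1$ when $h$ is the genus and $0$ otherwise. Call $\partial$ \emph{primitive} if the side polynomials have simple roots and all members of $B$ are irreducible; this holds generically. Integrating against the Euler characteristic gives the \emph{Gopakumar--Vafa numbers} of the family of compactified curves $C_P$:
\[n_h(\partial)=\int_B n_h(C_P)\,d\chi(P).\]
Their value for generic $\partial$ is denoted by $n_h(\Delta)$.

For $P$ exact, let $C_P^V$ be the curve obtained from $C_P$ by pulling apart, at each singular point, the groups of branches on which $V$ takes different values. Our main result is Theorem \ref{main}:

\begin{theorem*}
If $\partial$ is tempered and primitive, then for every $h$
\[\sum_{P\in B\ \mathrm{exact}}n_h(C_P^V)=n_h(\partial).\]
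\end{theorem*}

Thus an exact polynomial whose curve is smooth, or has only nodes with two distinct volumes at each, is counted once, in its own genus. The case $h=g$ is an existence and uniqueness statement:

\begin{theorem*}
If $\partial$ is tempered and primitive, exactly one $P\in B$ is exact with a volume function that is single-valued on the possibly singular curve $C_P$.
\end{theorem*}

A deformation argument then removes all assumptions on the boundary (Theorem \ref{bound}):

\begin{theorem*}
For any $\partial$, at most $n_h(\Delta)$ irreducible exact polynomials of genus $h$ have boundary $\partial$.
\end{theorem*}

One has $n_g(\Delta)=1$ and $n_{g-1}(\Delta)=2\area(\Delta)$. So a boundary carries at most one exact polynomial of genus $g$. In Section \ref{sec:ex} we compute all the $n_h$ for a family of polygons of unbounded genus, and we apply the bound to $A$-polynomials.

The proof is a Poincar\'e--Hopf argument. Along families of constant genus, the periods of $\eta$ give the differential of the \emph{integrated Mahler measure}
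\[E(P)=\iint_{\R^2}\big(m(P(e^ux,e^vy))-\text{its asymptotic value}\big)\,du\,dv.\]
This function is proper, and it increases along every arc leaving an exact polynomial, provided that the arc does not join branches of different volumes. The main difficulty is that $E$ is not smooth at singular curves. We deal with this by using stable maps and o-minimality.

Several ingredients have a history. The formula for the derivative of the periods is standard in the theory of regulators \cite{DK}; in genus one it is the basis of the argument in \cite{GM}. The function $E$ is the volume under the Ronkin function, studied for Harnack curves by Kenyon and Okounkov \cite{KO}. For the form $y\,dx$ on $\C^2$ the analogues of exact curves are the Boutroux curves, whose existence was studied by Bertola \cite{Be} and, by minimizing an energy, by Eynard and Oukassi \cite{EO}. Our treatment of Hilbert schemes in Section \ref{ss:hilb} follows Fantechi, G\"ottsche and van Straten \cite{FGS} and Migliorini and Shende \cite{MS}. The link between exactness and Gopakumar--Vafa numbers appears to be new. Two things are not proved here: a closed formula for $n_h(\Delta)$ for every polygon, and the smoothness of all the curves $C_P^V$ for generic $\partial$. See Remark \ref{open}.

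\section{Exact polynomials and their deformations}

We fix the notation, compute how the periods of $\eta$ vary, and deduce a first finiteness statement.

\subsection{Boundary data}

The lattice polygon $\Delta$ has non-empty interior, with $g$ lattice points inside and $b$ on the boundary. Let $I$ be the space of Laurent polynomials supported on the interior points. A \emph{boundary datum} $\partial$ is a choice of coefficients at the boundary points, non-zero at the vertices. The polynomials with these coefficients form an affine space $B=B(\partial)$ directed by $I$.

Reading each side counterclockwise gives the side polynomials. Together they have $b$ roots $t_1,\dots,t_b$, whose product is $(-1)^b$ and which determine $\partial$ up to a scalar. The boundary of an exact polynomial is tempered \cite[Section 1]{GM}. For tempered $\partial$ the vertex coefficients have a common modulus, which we take to be $1$. A factor of $P$ accounts for a subfamily of the $t_i$ with product $\pm1$. Hence primitive data contain a Zariski open set. Such a set meets the tempered data in a dense open subset, as these are Zariski dense.

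Let $Y$ be a smooth projective toric surface whose fan refines the normal fan of $\Delta$. The closure $C_P\subset Y$ of $\{P=0\}$ has arithmetic genus $g$ and avoids the fixed points of the torus. It meets $Y\setminus T$ in the $b$ points given by the $t_i$, transversally if $\partial$ is primitive. For irreducible $P$, let $X_P$ be the normalization of $C_P$. Its genus is the \emph{genus of $P$}, and its points outside $T$ are the \emph{punctures}.

Write $\log x=u+i\phi$, $\log y=v+i\psi$ and $\Omega=\frac{dx}x\wedge\frac{dy}y$, so that $d\eta=-\im\Omega$. Monomial changes of coordinates in $\mathrm{SL}_2(\Z)$ preserve $\eta$ and $\Omega$. We may therefore assume that no side of $\Delta$ is horizontal, and write
\begin{equation}\label{roots}
P=a\,x^ky^l\prod_j\big(y-y_j(x)\big).
\end{equation}
For $\delta$ supported on $\Delta$ put
\[\omega_\delta=-\frac{\delta}{y\,\partial_yP}\,\frac{dx}{x}.\]
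By adjunction, $\delta\mapsto\omega_\delta$ identifies $I$ with the space of sections of the dualizing sheaf of $C_P$. Let $A_P\subset I$ be the subspace on which $\omega_\delta$ is holomorphic on $X_P$. Its dimension is the genus of $P$.

Near a puncture there are monomial coordinates and a local parameter $t$ with $x=t^m$ and $y=y_0+O(t)$, where $y_0^{\pm1}$ is one of the $t_i$. If $\partial$ is tempered, then $\eta=O(|\log|t||)\,|dt|$ there. So $\eta$ defines a class in $H^1(X_P,\R)$, and we can set
\[\rho_P(\delta)=\int_{X_P}\re\omega_\delta\wedge\eta\qquad(\delta\in A_P).\]
The forms $\re\omega_\delta$ represent all of $H^1(X_P,\R)$. Therefore \emph{$P$ is exact if and only if $\rho_P=0$}.

A holomorphic form $\omega$ satisfies $\re\omega\wedge d\psi=dv\wedge\im\omega$ and $\re\omega\wedge d\phi=du\wedge\im\omega$. Applying Stokes' formula to $uv\im\omega_\delta$ gives
\begin{equation}\label{rho}
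\rho_P(\delta)=2\int_{X_P}v\,\re\omega_\delta\wedge d\phi
=2\int_{\C^*}\sum_j\log|y_j|\,\re\Big(\frac{-\delta}{y\,\partial_yP}\Big)(x,y_j)\,du\,d\phi .
\end{equation}

\subsection{Variation of the periods}

\begin{lemma}\label{var}
Consider an irreducible family of irreducible polynomials with Newton polygon $\Delta$. Over a dense open subset of it, the punctured curves $X_P$ form a smooth family, and every tangent vector $\delta$ has the following properties.
\begin{enumerate}
\item The form $\omega_\delta$ is holomorphic on $X_P$ except for simple poles at the punctures. Its residue at a puncture is $m$ times the derivative of $\log y_0$.
\item For every cycle $\gamma$ avoiding the punctures, the derivative of $\oint_\gamma\eta$ is $\im\oint_\gamma\omega_\delta$.
\end{enumerate}
In particular, if the family lies in $B(\partial)$ then $\delta\in A_P$.
\end{lemma}

\begin{proof}
The open subset exists by generic smoothness. Let $\xi$ be the velocity of the map $X_P\to Y$ in a local holomorphic trivialization of the family. The form $\iota_\xi\Omega$ on $X_P$ is holomorphic away from the punctures and does not depend on the trivialization. Computing at fixed $x$ gives
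\[-\iota_\xi\Omega=\frac{\dot y}{y}\,\frac{dx}{x}=\omega_\delta .\]
At a puncture the same computation with $x=t^m$ gives the residue. The second assertion follows from Cartan's formula and $d\eta=-\im\Omega$.
\end{proof}

\subsection{Finiteness}

The word \emph{definable} refers to the o-minimal structure $\R_{\mathrm{an},\exp}$; see \cite{DM}. By a theorem of Cluckers and Miller \cite[Theorem 1.3]{CM}, the algebra generated by globally subanalytic functions and their logarithms is stable under integration with parameters. The pairs $(P,\delta)$ with $P\in B$ irreducible and $\delta\in A_P$ form a semialgebraic set. So \eqref{rho} shows that $(P,\delta)\mapsto\rho_P(\delta)$ is definable.

An \emph{arc} is an injective definable $C^1$ map $s\mapsto Q_s$ on an interval $(0,\varepsilon)$, which we shrink freely. Definable functions of $s$ are eventually monotonic, of constant sign, and comparable with each other. After shrinking, the Zariski closure of an arc is irreducible, and the arc lies in any given dense open subset of that closure. Thus Lemma \ref{var} applies along arcs. In particular $\dot Q\in A_Q$ along any arc of irreducible polynomials in $B$.

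\begin{proposition}\label{finite}
For every $\partial$, the space $B(\partial)$ contains only finitely many irreducible exact polynomials.
\end{proposition}

\begin{proof}
They form a definable set. If it were infinite it would contain an arc. By Lemma \ref{var}, the holomorphic form $\omega_{\dot Q}$ would then have real periods. It would vanish, and so would $\dot Q$.
\end{proof}

\section{The integrated Mahler measure}

From now until Section \ref{ss:any}, the datum $\partial$ is tempered and primitive. We choose an origin in $B$ and a Hermitian norm on $I$. The aim of this section is to show that $\rho$ points outwards, both at infinity and around the exact polynomials.

\subsection{Behaviour at infinity}

Let $m$ denote the logarithmic Mahler measure. Put $N_P(u,v)=m(P(e^ux,e^vy))$ and $N_\infty(u,v)=\max_{(i,j)\in\Delta}(iu+jv)$. The Mahler measure of a polynomial is at least the logarithm of the modulus of any vertex coefficient, so $N_P\ge N_\infty$. Define
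\[E(P)=\iint_{\R^2}(N_P-N_\infty)\,du\,dv.\]

\begin{proposition}\label{infty}
The function $E$ is finite on $B$ and tends to $+\infty$ at infinity. Along any arc, $\frac{d}{ds}E(Q)=\frac1{4\pi}\rho_Q(\dot Q)$. Hence $\rho_Q(\dot Q)>0$ eventually along an arc that is oriented towards infinity.
\end{proposition}

\begin{proof}
Put $v_j=\log|y_j(x)|$ in \eqref{roots}. Since $\partial$ is tempered, the $v_j$ agree with linear functions $v_j^\infty(u)$ up to exponentially small errors as $u\to\pm\infty$. These functions are the corner points of $N_\infty(u,\cdot)$, and $\sum v_j=\sum v_j^\infty$ identically. Jensen's formula in $y$ and integration in $v$ give
\[E(P)=\frac1{4\pi}\int_{\C^*}\sum_j\big(v_j^2-(v_j^\infty)^2\big)\,du\,d\phi<\infty .\]
Along an arc, the derivative of the integrand is twice the integrand of the last integral in \eqref{rho}. It is absolutely integrable, locally uniformly in $s$, so Fubini's theorem gives the formula for $dE/ds$.

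By Mahler's inequality between the coefficients and the measure, $N_P-N_\infty\ge\log\|P\|-O(1)$ on the unit disc. Hence $E\to+\infty$. The last assertion follows because $\rho_Q(\dot Q)$ eventually has constant sign.
\end{proof}

\subsection{Stable limits}\label{ss:stable}

Let $Z\subset B$ be an irreducible closed subvariety whose general member has genus $h$. We use the properness of the moduli stack of stable maps \cite{FP} and resolution of singularities. They provide a smooth variety $\tilde Z$, a proper generically finite surjection $\nu:\tilde Z\to Z$, and a family of stable maps $\Sigma_z\to C_{\nu(z)}$, $z\in\tilde Z$, of arithmetic genus $h$. Outside a divisor with normal crossings, $\Sigma_z=X_{\nu(z)}$.

As $C_{\nu(z)}$ is integral, one component of $\Sigma_z$ maps birationally and the others are contracted. The map is an isomorphism over the smooth locus of $C_{\nu(z)}$. Indeed, a contracted part over a smooth point would be a tree of rational curves attached at one point, and that is unstable.

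Let $P$ be exact. Choose small disjoint balls around the singular points of $C_P$, and index by $i$ the branches at these points. Let $V_i$ be the value of $V$ at the centre of the branch $i$. For $Q$ near $P$, the curve $C_Q$ is smooth and connected outside the balls, and it meets their boundaries in circles $\gamma_i$.

\begin{definition}
Let $\Sigma$ be $X_Q$ or one of the curves $\Sigma_z$ above $Q$. It is \emph{compatible} if $V_i=V_j$ whenever $\gamma_i$ and $\gamma_j$ bound the same connected component of the preimage of the balls in $\Sigma$. A local branch $W$ of $Z$ at $P$ is \emph{compatible} if $X_Q$ is compatible for general $Q\in W$.
\end{definition}

Smoothing nodes does not change which circles are connected, so the compatibility of $\Sigma_z$ is locally constant in $z$. If $\Sigma_z$ is compatible, so is $X_{\nu(z)}$. Hence $X_Q$ is compatible for \emph{every} $Q$ in a compatible branch.

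Let $\cF$ be the Hodge bundle on $\tilde Z$, whose fibre $\cF_z$ consists of the sections of the dualizing sheaf of $\Sigma_z$. For general $z$, each $\omega\in\cF_z$ equals $\omega_\delta$ for a unique $\delta\in I$. By continuity the same holds for all $z$ on the smooth locus of $C_{\nu(z)}$. This defines a holomorphic bundle map $\kappa:\cF\to I$, $\omega\mapsto\delta$. Extending forms by zero embeds $A_{\nu(z)}$ in $\cF_z$. We extend $\rho$ to $\cF$ by $\rho(\omega)=\int_{\Sigma_z}\re\omega\wedge\eta$.

\begin{lemma}\label{hodge}
\begin{enumerate}
\item The function $\rho$ is continuous on $\cF$ and vanishes on $\ker\kappa$.
\item It vanishes on $\cF_z$ if and only if $P=\nu(z)$ is exact and $\Sigma_z$ is compatible.
\item Suppose that $P=\nu(z)$ is exact and $\Sigma_z$ is not compatible. Let $k_i$ be real numbers such that $k_i\neq k_j$ whenever $V_i\neq V_j$ for branches at the same point. Then $\sum_ik_i\Res_i\omega\ne0$ for some $\omega\in\cF_z$.
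\end{enumerate}
\end{lemma}

\begin{proof}
Near a node the family is $w_1w_2=c(z)$. There $\omega$ is a bounded multiple of $dw_1/w_1$, and $\eta$ is the restriction of a smooth form in $(w_1,w_2)$. On the part $|w_1|\ge|w_2|$ the integrand is therefore $O(1/|w_1|)$ times the area form of $w_1$, and likewise on the other part. Near the punctures it is $O(|\log|t||)$. Dominated convergence gives continuity. The second claim in (1) holds because $\eta$ vanishes on contracted components.

Group the branches of $C_P$ into classes according to whether they are connected in $\Sigma_z$ above the singular point. The restrictions to $X_P$ of the elements of $\cF_z$ are exactly the forms with at most simple poles at the centres of the branches whose residues add up to zero in each class. This gives (3).

If $\rho$ vanishes on $\cF_z$, it vanishes on $A_P$, so $P$ is exact. For exact $P$, Stokes' formula gives $\rho(\omega)=\pm2\pi\sum_iV_i\im\Res_i\omega$. This vanishes for all $\omega$ if and only if $V_i$ is constant on each class, which proves (2).
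\end{proof}

\subsection{Behaviour near an exact polynomial}

\begin{proposition}\label{local}
Let $P$ be exact. Let $Q_s$ be an arc tending to $P$ as $s\to0$, along which $X_{Q_s}$ is compatible. Then $\rho_Q(\dot Q)>0$ for small $s>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the period matrix.} Apply Section \ref{ss:stable} to the Zariski closure of the arc. The arc lifts to $\tilde Z$ and converges to a point $z$ above $P$, where $\Sigma_z$ is compatible. Let $z_1\cdots z_r=0$ be a local equation of the divisor.

Choose a symplectic basis of homology in which the $a$-cycles span a space containing the vanishing cycles. The $a$-periods of holomorphic sections of $\cF$ are holomorphic near $z$. By the nilpotent orbit theorem \cite{Sch}, the period matrix is
\[\tau=\sum_{i=1}^r\frac{\log z_i}{2\pi i}N_i+\tau_0 .\]
Here the $N_i$ are real positive semi-definite matrices, $\tau_0$ is holomorphic, and $\im\tau_0(z)$ is positive definite on $\bigcap\ker N_i$. Along the arc the arguments of the $z_i$ converge. Hence $R=\re\tau$ has a limit. Moreover each cycle, transported along the arc, winds boundedly in the necks and converges to a cycle of $\Sigma_z$. Since $\eta$ is exact on $\Sigma_z$, \emph{all periods of $\eta$ tend to $0$.}

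\emph{Step 2: a normal form for $S=\im\tau$.} We claim that in a suitable constant real basis
\begin{equation}\label{diag}
S_{ii}\ge c>0,\qquad S_{ij}=o\big(\min(S_{ii},S_{jj})\big)\quad(i\ne j).
\end{equation}
Group the functions $-\log|z_i|$ by their order of growth. This gives $S=\sum_{k=1}^lT_kM_k(s)$, with $T_1\gg\dots\gg T_l=1$ and $M_k(s)\to M_k$. For $k<l$, the matrix $M_k(s)$ is semi-definite and has the same kernel as $M_k$.

Put $K_0=\R^h$, $K_k=K_{k-1}\cap\ker M_k$ for $k<l$, and $K_l=0$. The form $M_k$ is positive definite on any complement $U_k$ of $K_k$ in $K_{k-1}$. Choose $U_l,\dots,U_1$ in this order, so that $U_j$ is $M_k$-orthogonal to $U_k$ for all $k>j$. This is achieved by correcting any complement by vectors of the spaces $U_k$, $k>j$. Take an $M_k$-orthonormal basis of each $U_k$. For $e\in U_j$ and $e'\in U_k$ with $j\le k$, we have $S(e,e')=T_k(M_k(e,e')+o(1))$. This proves \eqref{diag}.

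\emph{Step 3: the estimate.} Let $p+ir$ be the vector of $a$-periods of $\omega_{\dot Q}$. It is definable and non-zero. Write $\int$ for $\int_0^s$. By Lemma \ref{var} and Step 1, the $a$-periods of $\eta$ are $\int r$ and its $b$-periods are $\int(Rr+Sp)$. Riemann's bilinear relation gives
\[\rho_Q(\dot Q)=p\cdot\!\int\! Sp+r\cdot S\!\int\! r+\Big(p\cdot\!\int\! Rr-Rp\cdot\!\int\! r\Big).\]
This expression keeps its form in the basis of Step 2. The bracket is unchanged if we subtract from $R$ its limit, which is symmetric, so we may assume $R=o(1)$.

The functions $p_i$ and $r_i$ have constant signs, so $r$ is absolutely integrable. If $S_{ii}|p_i|$ is largest for the index $i$, then $(Sp)_i\sim S_{ii}p_i$ by \eqref{diag}. Hence all the $S_{jj}p_j$ are absolutely integrable as well. The diagonal terms add up to
\[D=\sum_i\Big(|p_i|\int S_{ii}|p_i|+S_{ii}|r_i|\int|r_i|\Big)>0 .\]

Consider an off-diagonal term $p_i\int S_{ij}p_j$. Let $k\in\{i,j\}$ be the index for which $|p_k|$ is eventually the larger. By \eqref{diag} the term is $o\big(|p_k|\int S_{kk}|p_k|\big)$, hence $o(D)$. The terms $r_iS_{ij}\int r_j$ are $o(D)$ for the same reason. Finally, if $w$ is eventually the largest of all the $|p_i|$ and $|r_i|$, the bracket is $o(w\int w)=o(D)$. Therefore $\rho_Q(\dot Q)=D(1+o(1))>0$.
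\end{proof}

\section{Counting exact polynomials}

We write the Euler characteristics of the Hilbert schemes as combinations of Euler obstructions. We localize each of these at the exact polynomials, and then identify the local terms.

\subsection{Hilbert schemes and Euler obstructions}\label{ss:hilb}

Let $Z\subset B$ be an irreducible closed subvariety. Its Nash blow-up carries the bundle $\cT$ of limits of tangent spaces. Above a sphere centred at $P$, call a section $\zeta$ of $\cT$ \emph{outward} if $\re\langle\zeta,Q-P\rangle>0$ at each point $Q$. We use the following facts.
\begin{enumerate}
\item[(E1)] The obstruction to extending an outward section without zeros inside the sphere is an integer. For a small sphere it is the local Euler obstruction $\Eu_Z(P)$, which is additive over the local branches \cite{Mac,BS}. For a large sphere it is $\int\Eu_Z\,d\chi$ \cite{STV}.
\item[(E2)] Every constructible function is uniquely a finite sum $\sum m_Z\Eu_Z$. The conormal varieties of the $Z$ with $m_Z\ne0$ are the components of its characteristic cycle. If $\pi$ is a proper map from a smooth variety, the characteristic cycle of $\pi_*1$ consists of covectors that annihilate the image of $d\pi$ at some point \cite{KS,Sa}.
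\item[(E3)] For a holomorphic function $c$ vanishing at $P$, let $\Phi_c(\varphi)$ be $\varphi(P)$ minus the Euler integral of $\varphi$ over the Milnor fibre of $c$ at $P$. Then $\Phi_c(\varphi)=0$ if $dc(P)$ is not in the characteristic cycle of $\varphi$. Vanishing cycles commute with proper direct images \cite{KS,Sa}.
\end{enumerate}

Let $\pi:\cH_n\to B$ be the relative Hilbert scheme, and put $\varphi_n=\pi_*1$, so that $\varphi_n(Q)=\chi(C_Q^{[n]})$. A point of $\cH_n$ is a pair $(Q,J)$, where $J$ is an ideal of colength $n$ in $\cO=\cO_{C_Q}$. Let $J^\vee=\mathcal{H}om(J,\cO)$, and let $\mathfrak t(J)=J\cdot J^\vee$ be the trace ideal. Let $\mathfrak c$ be the conductor of the normalization $\tilde\cO$.

\begin{lemma}\label{hilb}
The variety $\cH_n$ is smooth. The image of $d\pi$ at $(Q,J)$ contains every $\delta\in I$ whose germs at the singular points of $C_Q$ lie in $\mathfrak t(J)$. In particular it contains $A_Q$.
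\end{lemma}

\begin{proof}
Let $\mathcal I$ be the ideal in $Y$ of the subscheme $F$ defined by $J$. The scheme $\cH_n$ is cut out of the smooth variety $Y^{[n]}\times B$ by the $n$ equations $Q|_F=0$. Their linearization is
\[\Hom(\mathcal I,\cO_F)\oplus I\to\cO_F,\qquad(\theta,\delta)\mapsto\delta-\theta(Q).\]

Work at a point of $F$. By the Hilbert--Burch theorem, $Q=\det M$ for a square matrix $M$ with cokernel $J$, and $\mathcal I$ is generated by the maximal minors of $M$ with its last column removed. Replacing $M$ by $M+\varepsilon M'$ deforms $F$ inside the curve $Q+\varepsilon\operatorname{tr}(\adj M\cdot M')=0$. So the elements $\theta(Q)$ contain the ideal generated by the entries of $\adj M$. Over $\cO$, the rows of $\adj M$ generate $\Hom(J,\cO)$, because $M$ and $\adj M$ form a periodic resolution of $J$. This ideal is therefore $\mathfrak t(J)$, and the second assertion follows.

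Locally choose $f\in J$ with $J\tilde\cO=f\tilde\cO$. Then $f^{-1}\mathfrak c\subset J^\vee$, so $\mathfrak c\subset\mathfrak t(J)$. The map
\begin{equation}\label{adjoint}
I\to H^0(\cO/\mathfrak c)
\end{equation}
has kernel $A_Q$. It is onto, since $\cO/\mathfrak c$ has length $g-\dim A_Q$ on a Gorenstein curve. Hence the linearization is onto, and $\cH_n$ is smooth.
\end{proof}

\begin{corollary}\label{severi}
Write $\varphi_n=\sum_Z m_Z\Eu_Z$. If $m_Z\ne0$, then $T_QZ=A_Q$ for general $Q\in Z$.
\end{corollary}

\begin{proof}
By (E2) and Lemma \ref{hilb}, the conormal space of $Z$ at $Q$ annihilates $A_Q$. So $A_Q\subset T_QZ$. The reverse inclusion is Lemma \ref{var}.
\end{proof}

\subsection{An index formula}

\begin{proposition}\label{index}
Suppose that $T_QZ=A_Q$ for general $Q\in Z$. Then
\[\int\Eu_Z\,d\chi=\sum_{P\in Z\ \mathrm{exact}}\ \sum_W\Eu_W(P),\]
where $W$ runs over the compatible branches of $Z$ at $P$.
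\end{proposition}

\begin{proof}
If $Z$ is a point, it has genus $0$ and is exact, and the formula is clear. Otherwise choose $\tilde Z$ as in Section \ref{ss:stable}, dominating the Nash blow-up. The map $\kappa$ takes its values in $\cT$, as this is true generically.

Let $K\subset\tilde Z$ be the set of points $z$ such that $\rho$ vanishes on $\cF_z$. Above a small ball centred at an exact $P$, each connected component of $\tilde Z$ maps onto one branch of $Z$. By Lemma \ref{hodge} and Proposition \ref{finite}, $K$ is the finite union of the central fibres of the components lying above compatible branches.

We construct a continuous section $\zeta$ of $\cF$ on $\tilde Z\setminus K$ such that
\begin{enumerate}
\item $\rho(\zeta)>0$ everywhere;
\item $\re\langle\kappa\zeta,Q\rangle>0$ when $Q=\nu(z)$ is large;
\item $\re\langle\kappa\zeta,Q-P\rangle>0$ near the part of $K$ above $P$.
\end{enumerate}
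These conditions are open and convex. By a partition of unity, it is enough to satisfy them at each point separately. For (1) alone this is the definition of $K$.

Let $W$ be a compatible branch at $P$. Consider the set of $Q\in W\setminus\{P\}$ for which no $\delta\in A_Q$ satisfies both $\rho_Q(\delta)>0$ and $\re\langle\delta,Q-P\rangle>0$. It is definable near $P$. If it accumulated at $P$, it would contain an arc tending to $P$. But $\delta=\dot Q$ satisfies both inequalities along that arc, by Proposition \ref{local} and by the monotonicity of $\|Q-P\|$. So (1) and (3) can be met together. The same argument, with Proposition \ref{infty}, gives (1) and (2) together.

By (1) and Lemma \ref{hodge}, the section $\kappa\zeta$ of $\cT$ has no zero on $\tilde Z\setminus K$. It is outward on a large sphere, and on small spheres in the compatible branches. The obstruction for the large sphere is thus the sum of those for the small ones. By (E1), this is the stated formula multiplied by the degree of $\nu$.
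\end{proof}

\subsection{The contribution of an exact polynomial}

Let $P$ be exact. The curve $C_P^V$ is a partial normalization of $C_P$, and each of its singularities is a union of branches of a singularity of $C_P$. So it is integral, with planar singularities. Put $e=g-p_a(C_P^V)$, and agree that a Hilbert scheme of negative length is empty.

\begin{proposition}\label{contrib}
With $\varphi_n=\sum m_Z\Eu_Z$, and $W$ running over the compatible branches of $Z$ at $P$,
\[\sum_Zm_Z\sum_W\Eu_W(P)=\chi\big((C_P^V)^{[n-e]}\big).\]
\end{proposition}

\begin{proof}
Choose integers $k_i$ such that $k_i=k_j$ exactly when $V_i=V_j$. Regard $k$ as a locally constant function on the normalized branches, so that $\cO[k]$ is the local ring of $C_P^V$ above each singular point. Let $\lambda$ be a holomorphic primitive of $\Omega$ on the balls, and define near $P$ the holomorphic function
\[c(Q)=\sum_ik_i\oint_{\gamma_i\subset C_Q}\lambda .\]
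As in Lemma \ref{var}, $dc_P(\delta)=-2\pi i\sum k_i\Res_i\omega_\delta$. By Stokes' formula, $c(Q)=0$ whenever $X_Q$ is compatible.

\emph{Step 1: reduction to Milnor fibres.} If $W$ is compatible, then $c$ vanishes on $W$ and $\Phi_c(\Eu_W)=\Eu_W(P)$. If $W$ is not compatible, Lemma \ref{hodge}(3) shows that $dc_P$ vanishes on no limit of tangent spaces of $W$ at $P$. Then $\Phi_c(\Eu_W)=0$ by (E3). So the left-hand side of the proposition is
\[\Phi_c(\varphi_n)=\int_{C_P^{[n]}}\big(1-\chi(\mathrm{MF}_J)\big)\,d\chi(J),\]
where $\mathrm{MF}_J$ is the Milnor fibre of $c\circ\pi$ at $(P,J)$. Call $J$ \emph{split} if $kJ\subset J$ at every singular point. We show that the integrand is $1$ if $J$ is split and $0$ otherwise.

\emph{Step 2: ideals that are not split.} Suppose that $kJ\not\subset J$ at some singular point. The module $J$ is reflexive, so $k\,\mathfrak t(J)\not\subset\cO$. By Rosenlicht duality, some local section $\omega$ of $\mathfrak t(J)\,\omega_{C_P}$ has $\sum k_i\Res_i\omega\ne0$ at this point. Since \eqref{adjoint} is onto, there is $\delta\in I$ such that $\omega_\delta$ has the polar part of $\omega$ there and no other pole. By Lemma \ref{hilb}, $\delta$ is in the image of $d\pi$, and $dc_P(\delta)\neq0$. So $c\circ\pi$ is a submersion at $(P,J)$, and $\chi(\mathrm{MF}_J)=1$.

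\emph{Step 3: split ideals.} Adding distinct smooth points to the subscheme multiplies the germ of $\cH_n\to B$ by a smooth factor. So we may assume $n\ge2g-1$. Then the Abel map from $\cH_n$ to the relative compactified Jacobian $\mathcal J$ is smooth \cite{AK}. Thus $\mathcal J$ is smooth, and we may compute the Milnor fibre at the point $[J]$ of $\mathcal J$.

For $t\in S^1$ and $Q$ near $P$, let $L_t$ be the flat line bundle on $C_Q$ obtained by gluing the trivial bundles inside and outside the balls by $t^{k_i}$ along $\gamma_i$. Tensoring with $L_t$ defines an action of $S^1$ on $\mathcal J$ above a neighbourhood of $P$, which preserves $Q$. It fixes $[J]$, because $t^k$ acts on $J$ inside the balls.

Suppose that the action fixes a sheaf on $C_Q$. Its pull-back to $X_Q$ modulo torsion is a line bundle, so every $L_t$ is trivial on $X_Q$. A unitary flat bundle that is holomorphically trivial has trivial holonomy. Hence $\sum k_i[\gamma_i]=0$ in $H_1(X_Q,\Z)$. As the part outside the balls is connected, this means that $X_Q$ is compatible, and so $c(Q)=0$. The Milnor fibre, taken in an invariant ball, therefore carries a circle action without fixed points. Its Euler characteristic is $0$.

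\emph{Step 4: the split locus.} The split ideals are the $\cO_{C_P^V}$-submodules of the conductor $\mathfrak c'$ of $C_P^V\to C_P$. Both curves are Gorenstein, so $\mathfrak c'$ is invertible on $C_P^V$ and has colength $e$ in $\cO_{C_P}$. Thus $J'\mapsto\mathfrak c'J'$ is a bijective morphism from $(C_P^V)^{[n-e]}$ onto the split locus.
\end{proof}

\begin{theorem}\label{main}
Let $\partial$ be tempered and primitive. For every $h$,
\[\sum_{P\in B\ \mathrm{exact}}n_h(C_P^V)=n_h(\partial).\]
In particular, exactly one $P\in B$ is exact with $V$ single-valued on $C_P$.
\end{theorem}

\begin{proof}
Corollary \ref{severi} and Propositions \ref{index} and \ref{contrib} give
\[\int_B\chi(C_Q^{[n]})\,d\chi(Q)=\sum_{P\ \mathrm{exact}}\chi\big((C_P^V)^{[n-g+p_a(C_P^V)]}\big).\]
Multiply by $q^{n+1-g}$, sum over $n$, and compare coefficients. For the last assertion, recall that $n_h(C)$ is $1$ for $h=p_a(C)$ and $0$ for $h>p_a(C)$ \cite[Appendix B]{PT}. So $n_g(\partial)=\chi(B)=1$, while $n_g(C_P^V)$ is $1$ if $C_P^V=C_P$ and $0$ otherwise.
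\end{proof}

\subsection{Arbitrary boundary data}\label{ss:any}

We need the following positivity. If $C$ has geometric genus $h_0$, then
\begin{equation}\label{pos}
n_h(C)\ge0\quad\text{for all }h,\qquad n_{h_0}(C)\ge1 .
\end{equation}
Indeed, $\sum n_h(C)z^{2(h-h_0)}$ is a product of polynomials attached to the singular points \cite[Appendix B]{PT}. By Maulik's theorem \cite{Mau}, each factor is, up to a power of $z$, the extreme coefficient of the HOMFLY polynomial of the link of the singularity. This link is the closure of a positive braid, so that coefficient counts normal rulings \cite{Ru} and has non-negative coefficients. Its constant term is the multiplicity of the $\delta$-constant stratum \cite{FGS}, which is positive.

The number $n_h(\partial)$ is a constructible function of $\partial$. It therefore has a constant value $n_h(\Delta)$ on a Zariski open set of primitive data.

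\begin{theorem}\label{bound}
For any $\partial$, the space $B(\partial)$ contains at most $n_h(\Delta)$ irreducible exact polynomials of genus $h$.
\end{theorem}

\begin{proof}
We may assume that $\partial$ is tempered. Let $P$ be irreducible and exact, of genus $h$. We show that every tempered $\partial'$ close to $\partial$ is the boundary of an exact polynomial of genus $h$ close to $P$. This suffices: distinct polynomials $P$ yield distinct ones for $\partial'$, and we can take $\partial'$ generic and apply Theorem \ref{main} and \eqref{pos}.

The normal sheaf of $X_P\to Y$ has Euler characteristic $-K_Y\cdot C_P+h-1=b+h-1$. So this map lies in an irreducible analytic germ $M$ of deformations, with varying source, of dimension at least $b+h-1$. The maps in $M$ are the normalizations of curves $C_Q$, where $Q$ has Newton polygon $\Delta$, is close to $P$, and is taken up to a scalar. Replace $M$ by an irreducible component of the finite cover on which the roots $t_i$ are ordered. Choose $2h$ cycles that avoid the punctures and form a basis of $H_1(X_P,\Z)$. Define the real analytic map
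\[\Psi=(\log t_1,\dots,\log t_{b-1},\ \text{periods of }\eta):M\to\C^{b-1}\times\R^{2h}.\]

Lemma \ref{var} applies on the complement $M^\circ$ of a proper analytic subset, which we take to be smooth and which is connected. There $\delta\mapsto\omega_\delta$ embeds the tangent space into the space of forms with at most simple poles at the punctures. That space has dimension at most $b+h-1$. So $\dim M=b+h-1$, there are $b$ distinct punctures, and the embedding is onto.

By the same lemma, $d\Psi$ records the residues of $\omega_\delta$ and the imaginary parts of its periods. It is therefore invertible on $M^\circ$, and its determinant has constant sign. By Proposition \ref{finite}, $P$ is isolated in its fibre, so $\Psi$ has a local degree at $P$. For a general value near $\Psi(P)$, this degree is, up to sign, the number of preimages near $P$. Some such values are attained, since $\Psi$ is open on the dense set $M^\circ$. So the degree is non-zero, and the image of every neighbourhood of $P$ contains a neighbourhood of $\Psi(P)$. A preimage of the point given by the roots of $\partial'$ and zero periods is the required polynomial.
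\end{proof}

The factors of a polynomial with boundary $\partial$ have finitely many possible boundary data, up to monomials and scalars. So $B(\partial)$ also contains only finitely many products of exact polynomials.

\section{Examples and $A$-polynomials}\label{sec:ex}

\subsection{The two highest genera}

Let $g\ge1$. The space $\cH_1$ is the universal curve. Its part above the boundary of $Y$ consists of $b$ copies of $B$, and the rest is a bundle of affine spaces over $T$. Hence $\chi(\cH_1)=b$. On the other hand, $\chi(\cH_1)=(2-2g)\,n_g+n_{g-1}$. By Pick's formula,
\[n_g(\Delta)=1,\qquad n_{g-1}(\Delta)=b+2g-2=2\area(\Delta).\]
For $g=1$ this makes the finiteness theorem of \cite[Section 4]{GM} explicit. Any boundary carries at most $b+1\le10$ irreducible exact polynomials, of which at most one has genus $1$.

\subsection{A family of unbounded genus}

Fix $d\ge2$ and $\beta\in(-2,2)$, and consider
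\[P=y+y^{-1}+x^d+c_{d-1}x^{d-1}+\dots+c_1x+\beta .\]
Here $g=d-1$ and $b=4$, and the boundary is tempered and primitive. Up to a scalar and a translation by $T$, this is the general tempered boundary for this triangle.

Separating the part of a subscheme that lies on the boundary of $Y$ gives
\[\sum\chi(\cH_n)q^n=(1-q)^{-4}\sum\chi(\cH_n^\circ)q^n,\]
where $\cH_n^\circ$ parametrizes subschemes $F$ contained in $T$. The fibres of $\cH_n^\circ\to T^{[n]}$ are empty or affine spaces. For $1\le n\le d-1$, the monomials $x,\dots,x^{d-1}$ span the subalgebra of $\cO_F$ generated by $x$. So the image consists of those $F$ for which $y+y^{-1}$ lies in this subalgebra. The action $x\mapsto\lambda x$ of $\C^*$ preserves this set and has no fixed point, whence $\chi(\cH_n^\circ)=0$. Therefore
\[\sum_hn_h\,q^{g-h}(1-q)^{2h-2}\equiv(1-q)^{-4}\pmod{q^{g+1}}.\]
This determines the $n_h$:
\[\sum_hn_h\,(q-2+q^{-1})^h=\frac{q^d-2+q^{-d}}{q-2+q^{-1}},\qquad n_h=\frac d{h+1}\binom{d+h}{2h+1}.\]

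For $d=2$, the five exact polynomials are the four nodal ones and the one with $c_1=0$. For $d=3$ the numbers in genus $0,1,2$ are $9,6,1$. For every $d$, the polynomial $y+y^{-1}+x^d+\beta$ is exact, being pulled back from genus $0$ by $x\mapsto x^d$. Its curve is smooth, so it is the only exact polynomial of genus $d-1$ in the family.

\subsection{Fields of definition of $A$-factors}

As in \cite{GM}, an \emph{$A$-factor} is an irreducible factor over $\overline\Q$ of the $A$-polynomial of a $3$-manifold with toric boundary. It is exact, and the roots of its side polynomials are roots of unity \cite{CCGLS}. If one vertex coefficient is scaled to $1$, the boundary coefficients therefore generate a subfield $k$ of a cyclotomic field.

\begin{corollary}
The coefficients of an $A$-factor with Newton polygon $\Delta$ and genus $h$ generate an extension of $k$ of degree at most $n_h(\Delta)$. In particular, an $A$-factor of genus $g$ is determined by its boundary and is defined over $k$.
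\end{corollary}

\begin{proof}
An $A$-polynomial has rational coefficients. So the conjugates over $k$ of an $A$-factor are again $A$-factors, with the same boundary and the same genus. Apply Theorem \ref{bound}.
\end{proof}

\begin{remark}\label{open}
The class of $\eta$ is a section of the Hodge bundle, whose Euler class is $\lambda_h$. By a theorem of Bousseau \cite{Bo}, integrals of $\lambda_h$ over spaces of curves in toric surfaces are governed by the refined tropical counts of Block and G\"ottsche \cite{BG}. We therefore expect $\sum_hn_h(\Delta)(q-2+q^{-1})^h$ to be the refined count of rational tropical curves of degree $\Delta$ with fixed ends. We also expect that for generic tempered $\partial$ all the curves $C_P^V$ are smooth. There would then be exactly $n_h(\Delta)$ exact polynomials of genus $h$. Neither statement is proved or used here.
\end{remark}

\end{document}
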